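\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\rec}{rec}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
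\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title{On the almost simple Galois groups of extensions of quadratic fields ramified above a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gross asked for a nonsolvable number field ramified at only one prime $p$. We consider a stronger question: does the Galois group unramified outside $p$ have infinitely many almost simple quotients? We answer it affirmatively over an imaginary quadratic field $K$ in which $p$ splits, for all but finitely many pairs $(p,K)$. For a set of primes $n$ of density one, one of $\PSL_n(\F_{p^s})$, $\PSU_n(\F_{p^s})$, $A_n$, $S_n$ is such a quotient. It follows that for every prime $p$, including $p=2$, the answer is affirmative over almost all quadratic fields, real or imaginary.
\end{abstract}

\section{Introduction}

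Let $K$ be a number field, $p$ a prime, and $G_{K,p}$ the Galois group of the maximal extension of $K$ unramified outside $p$ and $\infty$. Class field theory describes the abelian quotients of $G_{K,p}$. To find nonsolvable quotients one can reduce modulo $p$ the $p$-adic Galois representations of automorphic forms of $p$-power level. The difficulty is to show that these reductions have large image.

Gross \cite{Gro} conjectured that $G_{\Q,p}$ always has a nonsolvable finite quotient. For $p\geq 11$ one is provided by modular forms of level one, as Serre showed. The primes $p\leq 7$ were treated by Demb\'el\'e \cite{Dem}, Demb\'el\'e, Greenberg and Voight \cite{DGV} and Dieulefait \cite{Die}, using computed Hecke eigenvalues. These methods give finitely many fields for each $p$. Infinite families of simple groups in characteristic $p$ were realized by Wiese \cite{Wie} and by Khare, Larsen and Savin \cite{KLS}. Their method, like the good-dihedral primes of \cite{KW}, forces a large image through a large inertia group at a second prime, so it gives no quotient of $G_{K,p}$. The large fields of Chenevier \cite{Che} and of Chenevier and Clozel \cite{CC} also need two primes.

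In this paper we force a large image by a condition at $p$ itself. We assume throughout:
\begin{quote}
(H) \ $K$ is imaginary quadratic and $p$ splits in $K$. If $p\in\{2,3,5,7,13\}$, the discriminant of $K$ has a prime factor $q\geq 29$.
\end{quote}
The second sentence excludes only finitely many pairs $(p,K)$. For $p=2$ one can take $K=\Q(\sqrt{-31})$. Our main result (Theorem \ref{main}) is that, \emph{for a set of primes $n$ of density one, $G_{K,p}$ has a quotient isomorphic to $\PSL_n(\F_{p^s})$ or $\PSU_n(\F_{p^s})$ for some $s$, or to $A_n$ or $S_n$}.

The local condition is the Steinberg representation of $\GL_n(\Q_p)$ twisted by an unramified character of order $n$. The twist does not change the central character, but it puts a scalar of order $n$ in the residual image, which is a subgroup of $\SL_n(\overline{\F}_p)$. Class field theory then leaves very few possibilities for this image. To construct forms with this local component and no other ramification, we start from the symmetric powers of Newton and Thorne \cite{NT} and use a congruence modulo $n$.

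Several ingredients are borrowed. Definite unitary groups were used to build fields with restricted ramification in \cite{Che}. Changing a local type by a congruence goes back to Carayol \cite{Cy}, and the harmless auxiliary prime of Section \ref{sec:ex} to Diamond and Taylor \cite{DT}. The weight one argument of \S\ref{sec:extra} is that of Khare \cite{Kh}.

As a consequence, for every $p$, almost every quadratic field has infinitely many almost simple Galois groups unramified outside $p$ and $\infty$ (Corollary \ref{quad}). We know of no earlier result of this kind for any quadratic field and any prime. The limits of the method are described in Remarks \ref{status} and \ref{limits}.

\subsection*{Notation}
We write $G_L$ for the absolute Galois group of a field $L$, $c$ for a complex conjugation, $D$ for the discriminant of $K$, and $\p$ for a fixed prime of $K$ above $p$, so that $K_\p=\Q_p$. The letter $n=2m+1$ always denotes a prime with $n>23$ and $n\nmid pD$. For each prime $\ell$ we fix an isomorphism $\overline{\Q}_\ell\cong\C$. The $p$-adic cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. We denote by $\rec$ the local Langlands correspondence, by $\WD$ the Frobenius semisimple Weil--Deligne representation, and by $\St$ the Steinberg representation of $\GL_n(\Q_p)$. We fix an unramified character $\eta$ of $\Q_p^\times$ of order $n$, and also write $\eta$ for the corresponding characters of $\PGL_n(\Q_p)$ and $G_{\Q_p}$.

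\section{Preliminaries on groups of prime degree}

In prime dimension, Aschbacher's list of classes of linear groups is short. The following lemma is well known (see \cite{DZ} for characteristic zero).

\begin{lemm}\label{tri}
Let $\Gamma\subset\SL_n(\overline{\F}_p)$ be a finite irreducible subgroup containing the group $Z$ of scalars of order dividing $n$. Then one of the following holds.
\begin{enumerate}
\item $\Gamma$ is monomial. It then has an abelian normal subgroup whose quotient is a transitive subgroup of $S_n$.
\item The largest normal $n$-subgroup $R$ of $\Gamma$ is extraspecial of order $n^3$ with centre $Z$, and the action on $R/Z$ embeds $\Gamma/R$ in $\SL_2(\F_n)$.
\item $\Gamma$ has an irreducible quasisimple normal subgroup $E$, and $\Gamma/Z$ is almost simple with socle $E/Z(E)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $n$ is prime, an imprimitive $\Gamma$ is monomial. Let $\Gamma$ be primitive. By Clifford's theorem each normal subgroup is scalar or irreducible.

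Suppose that some Sylow subgroup $R$ of the Fitting subgroup is not scalar. It is irreducible of degree $n$, hence an $n$-group. Its characteristic abelian subgroups lie in $Z$. By P.~Hall's theorem on groups of symplectic type $R$ is extraspecial, and its degree shows that $|R|=n^3$. The action of $\Gamma$ on $R/Z$ preserves the commutator pairing. An element acting trivially induces an inner automorphism of $R$, so it lies in $R$ by Schur's lemma. This is case 2.

Otherwise the Fitting subgroup is $Z$. The product $E$ of the components of $\Gamma$ is then nontrivial, hence irreducible. The representation of $E$ is a tensor product with one factor of dimension at least $2$ for each component, so there is a single component. Its centralizer is $Z$, which gives case 3.
\end{proof}

We call $n$ \emph{projective} if $n=(t^d-1)/(t-1)$ for a prime power $t$ and some $d\geq2$. If $d=2$ then $t$ is a power of $2$. So there are $O(X^{1/2}\log X)$ projective primes up to $X$. We will use the following consequence of the classification of finite simple groups (see \cite{Gu}).

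\begin{lemm}\label{perm}
If the prime $n>23$ is not projective, a transitive subgroup of $S_n$ is $A_n$, $S_n$, or $\Z/n\Z\rtimes C$ with $C$ cyclic of order dividing $n-1$.
\end{lemm}

\section{Conjugate self-dual representations}

In this section we recall the automorphic results that we need. We say that a cuspidal automorphic representation $\Pi$ of $\GL_n(\A_K)$ is \emph{standard} if $\Pi^c\cong\Pi^\vee$, its central character is trivial, and $\Pi_\infty$ has the infinitesimal character of the trivial representation. The next theorem is \cite[Theorem 2.1.1]{BLGGT} together with \cite{Ca1,Ca2}, after a Tate twist by $m$.

\begin{theo}\label{gal}
A standard $\Pi$ is tempered. For each prime $\ell$ there is a semisimple representation $\rho_\ell(\Pi):G_K\to\SL_n(\overline{\Q}_\ell)$ such that:
\begin{enumerate}
\item $\rho_\ell(\Pi)^c\cong\rho_\ell(\Pi)^\vee$;
\item above $\ell$ it is de Rham with Hodge--Tate weights $-m,\dots,m$;
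\item $\WD(\rho_\ell(\Pi)|_{G_{K_w}})\cong\rec(\Pi_w)$ at every finite place $w$, including those above $\ell$.
\end{enumerate}
\end{theo}

Let $G/\Q$ be the unitary group of the form $\sum x_i\bar x_i$ on $K^n$. It is compact at infinity and, as $n$ is odd, quasi-split at every prime. The choice of $\p$ identifies $G(\Q_p)$ with $\GL_n(\Q_p)$.

\begin{theo}\label{bc}
\begin{enumerate}
\item An automorphic representation $\pi$ of $G(\A_\Q)$ has an isobaric base change $\Pi$ to $\GL_n(\A_K)$. It is compatible with local base change at the split primes and at almost all other primes, and with infinitesimal characters.
\item If $\Pi$ is standard, then at every place $q$ the representation $\pi_q$ lies in the tempered $L$-packet with base change $\Pi_q$.
\item Conversely, let $\Pi$ be standard. Choose $\pi_q$ in this packet for each prime $q$, spherical for almost all $q$, and let $\pi_\infty$ be trivial. Then $\bigotimes_q\pi_q$ is automorphic, with trivial central character.
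\end{enumerate}
\end{theo}

For part 1 see \cite{Sh} and \cite[\S6]{Wh}. Parts 2 and 3 are the case of a cuspidal parameter in the endoscopic classification \cite{Mok}, \cite[Theorem 1.7.1]{KMSW}.

\begin{rema}\label{status}
Like Arthur's classification, \cite{Mok} and \cite{KMSW} rest on the stabilization of the twisted trace formula, and through it on the twisted weighted fundamental lemma. We use Theorem \ref{bc} as stated, so our results share that dependence.
\end{rema}

If $q$ is unramified in $K$, let $U_q\subset G(\Q_q)$ be the hyperspecial subgroup stabilizing the standard lattice. If $q\mid D$, let $U_q$ be a special maximal compact subgroup. When $q$ does not split, a Borel subgroup of $G(\Q_q)$ has torus $(K_q^\times)^m\times\U(1)(\Q_q)$, and we may assume that $U_q$ contains its maximal compact subgroup. For unitary unramified characters $\chi_i$ of $K_q^\times$, let $I(\chi)$ be the normalized induction of $(\chi_1,\dots,\chi_m,1)$. By the Iwasawa decomposition it has a nonzero $U_q$-fixed vector. By the construction of tempered packets, its summands have as base change the unramified representation with parameter
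\begin{equation}\label{par}
\chi_1\oplus\dots\oplus\chi_m\oplus1\oplus\chi_m^{-1}\oplus\dots\oplus\chi_1^{-1}.
\end{equation}

\begin{lemm}\label{sph}
If $q$ does not split in $K$, a tempered irreducible representation of $G(\Q_q)$ with a nonzero $U_q$-fixed vector is a summand of some $I(\chi)$.
\end{lemm}

\begin{proof}
Its spherical function lies in the support of the spherical Plancherel measure. By \cite[Theorem 5.1.2]{Mac} this support consists of the spherical functions of the $I(\chi)$, provided we are in Macdonald's standard case. This holds at a hyperspecial vertex. It also holds for $q\mid D$, because the ramified group is residually split and all parameters of its Iwahori--Hecke algebra equal $q$.
\end{proof}

\section{Representations with full centre}

We now isolate the property of residual representations on which the argument rests.

\begin{defi}
A continuous semisimple representation $r:G_{K,p}\to\SL_n(\overline{\F}_p)$ has \emph{full centre} if $r^c\cong r^\vee$ and the image of $r$ contains a scalar of order $n$.
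\end{defi}

\begin{lemm}\label{centre}
Let $\Pi$ be standard and unramified outside $p$, with $\Pi_\p\cong\St\otimes\eta$. Then the semisimplified reduction $r$ of $\rho_p(\Pi)$ has full centre.
\end{lemm}

\begin{proof}
By Theorem \ref{gal} we only have to find the scalar. The restriction of $\rho_p(\Pi)$ to $G_{K_\p}$ is semistable. On its filtered $(\varphi,N)$-module, $\varphi$ has eigenvalues $\eta(p)p^j$ for $-m\leq j\leq m$.

Let $W_j$ be the sum of the eigenlines of slope at most $j$. It is stable under $\varphi$ and $N$, and its Newton number is $-m+\dots+j$. This is also the sum of the $\dim W_j$ smallest Hodge--Tate weights, so the Hodge number of $W_j$ is at least its Newton number. Weak admissibility gives equality. Hence each $W_j$ corresponds to a subrepresentation, and
\[
(\rho_p(\Pi)|_{G_{K_\p}})^{\rm ss}\cong\bigoplus_{j=-m}^{m}\eta\,\epsilon^{-j}.
\]
Choose a Frobenius element $\sigma\in G_{K_\p}$ with $\epsilon(\sigma)=1$. All eigenvalues of $r(\sigma)$ are equal to the reduction of $\eta(\sigma)$, which has order $n$ because $n\neq p$. So a suitable $p$-power of $r(\sigma)$ is a scalar of order $n$.
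\end{proof}

\section{Analysis of the images I (geometric classes)}

We begin with a lemma that tells us which primes $n$ to use. For $a\geq1$ let $\cL_a$ be the set of finite Galois extensions $L/K$, unramified outside $p$, such that $\Gal(L/K)$ either has order at most $120$, or has a cyclic subgroup of index at most $2$ whose order is not divisible by $p^a$. Note that $K\in\cL_a$.

\begin{lemm}\label{cft}
The set $\cL_a$ is finite. If $n$ is large enough in terms of $K$, $p$ and $a$, no $L\in\cL_a$ has a cyclic extension of degree $n$ unramified outside $p$.
\end{lemm}

\begin{proof}
By Hermite's theorem, $K$ has finitely many extensions of degree at most $120$ unramified outside $p$. For any number field $L$, class field theory shows that $G_{L,p}^{\rm ab}$ is the product of a finite group and finitely many copies of $\Z_p$. It therefore has finitely many open subgroups of index not divisible by $p^a$. Applied to $K$ and its quadratic extensions unramified outside $p$, this proves the first assertion. Applied to each $L\in\cL_a$, the same description gives the second.
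\end{proof}

\begin{theo}\label{geom}
Fix $a\geq1$. Let $n$ be a sufficiently large prime which is not projective and satisfies $p^a\nmid n^2-1$. Let $r$ have full centre, and let $\Gamma$ be its image. Then $\Gamma$ is irreducible and has no quotient of order $n$. Moreover, either $\Gamma$ is an extension of $A_n$ or $S_n$ by an abelian group, or it is in case 3 of Lemma \ref{tri}.
\end{theo}

Lemma \ref{cft} with $L=K$ shows that $\Gamma$ has no quotient of order $n$. We go through the remaining possibilities in turn.

\subsection{Reducible case}
Suppose that $r$ has a constituent of dimension $d<n$. Its determinant sends a scalar $\zeta\in\Gamma$ of order $n$ to $\zeta^d\neq1$. The image of this determinant is then cyclic of order divisible by $n$, which is impossible. Hence Lemma \ref{tri} applies to $\Gamma$.

\subsection{Imprimitive case}
By Lemma \ref{perm} we need only exclude a quotient $\Z/n\Z\rtimes C$ with $|C|$ dividing $n-1$. The field cut out by $C$ would belong to $\cL_a$ and have a cyclic extension of degree $n$ unramified outside $p$. This contradicts Lemma \ref{cft}.

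\subsection{Extraspecial case}\label{sec:extra}
Suppose that we are in case 2 of Lemma \ref{tri}, and put $H=\Gamma/R\subset\SL_2(\F_n)$. We use Dickson's list of subgroups.

If $n\nmid|H|$, then either $|H|\leq120$, or $H$ has a cyclic subgroup of index at most $2$ and order dividing $n\pm1$. The field cut out by $H$ lies in $\cL_a$, and $R/Z\cong(\Z/n\Z)^2$ contradicts Lemma \ref{cft}. If $H$ has a normal subgroup of order $n$, the quotient is cyclic of order dividing $n-1$, and the lemma is contradicted again.

There remains $H=\SL_2(\F_n)$. Since $r^c\cong r^\vee$, the field cut out by $r$ is Galois over $\Q$. Conjugation on $R/Z$ gives an absolutely irreducible representation
\[
\tau:G_\Q\longrightarrow\GL_2(\F_n).
\]
The relation $r^c\cong r^\vee$ also shows that $c$ inverts $Z$. By the commutator pairing, $\det\tau(c)=-1$.

The representation $\tau$ is unramified outside $pD$, in particular at $n$. Inertia at a prime dividing $D$ has image of order at most $2$. Wild inertia at $p$ has image of order at most $p^{2a}$, because $|\GL_2(\F_n)|=n(n-1)(n^2-1)$. By \cite[\S4.9]{Se}, the conductor exponent of $\tau$ at a given prime is bounded in terms of the order of the image of wild inertia. So the conductor of $\tau$ divides an integer $N\geq5$ depending only on $K$, $p$ and $a$. We may assume $n\nmid N$.

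By Serre's conjecture \cite{KW} and its refinement to weight one (\cite[Theorem 4.5]{Ed} and \cite{CV}), $\tau$ comes from a Katz cusp form of weight one on $\Gamma_1(N)$ over $\overline{\F}_n$. For large $n$, the finitely generated $\Z[1/N]$-module $H^1(X_1(N),\omega(-\text{cusps}))$ has no $n$-torsion, so all such forms lift to characteristic zero. By \cite{DS}, $\tau$ is then the reduction of the Artin representation of a weight one newform of level dividing $N$. There are finitely many of these, so $|\tau(G_\Q)|$ is bounded independently of $n$. For large $n$ this contradicts $H=\SL_2(\F_n)$, and Theorem \ref{geom} is proved.

\section{Existence of forms with a twisted Steinberg component}\label{sec:ex}

Our aim here is to construct the representations required by Lemma \ref{centre}. Hypothesis (H) provides the starting point.

\begin{lemm}\label{seed}
There is a newform $f$ of weight $2$ and trivial character whose component at $p$ is an unramified twist of the Steinberg representation, and whose projective local parameters become unramified over $K$ at all other primes.
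\end{lemm}

\begin{proof}
If $p\notin\{2,3,5,7,13\}$, the curve $X_0(p)$ has positive genus, and we take $f$ of level $p$.

Otherwise let $q\geq29$ be a prime dividing $D$. One of the two cyclic maximal tori of $\PGL_2(\F_q)$, of order $q\mp1$, has a character $\theta$ of order $4$. Let $\sigma$ be the associated irreducible representation of $\PGL_2(\F_q)$. It has dimension $q\pm1$, and its character has absolute value at most $2$ on nontrivial semisimple elements.

Let $\mathcal O$ be a maximal order in the quaternion algebra ramified at $p$ and $\infty$. The group $\Delta=\mathcal O^\times/\{\pm1\}$ has order at most $12$, and it embeds in $\PGL_2(\F_q)$ as a group of semisimple elements. Hence
\[
\dim\sigma^{\Delta}\geq (q-1-2\cdot11)/|\Delta|>0.
\]
So the quaternion algebra has an automorphic representation with trivial central character which is trivial at infinity, has maximal level away from $q$, and contains $\sigma$ at $q$. It is not one-dimensional. Let $f$ be the newform given by the Jacquet--Langlands correspondence. It has the required component at $p$ and is unramified outside $pq$. Inertia at $q$ acts through the tame characters $\theta\oplus\theta^{-1}$. Their ratio has order $2$, so it becomes trivial over the ramified extension $K_q$.
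\end{proof}

We next recall the Euler--Poincar\'e formula for $P=\PGL_n(\Q_p)$. Let $I$ be an Iwahori subgroup and $\tilde I$ its normalizer. The quotient $\tilde I/I\cong\Z/n\Z$ permutes the vertices of the chamber cyclically, and $\eta$ is a faithful character of it. Since $n$ is prime, the stabilizer $P_F$ of a facet $F$ other than a chamber is parahoric, so $\eta$ is trivial on it. Since $n$ is odd, all stabilizers preserve orientations. For an admissible representation $V$ of $P$, put
\[
\EP(V)=\sum_{F}(-1)^{\dim F}\dim V^{P_F},
\]
where $F$ runs over the facets of the building modulo $P$. By a theorem of Casselman (\cite{Cas}; see \cite[\S2]{Ko}), and because $n-1$ is even, an irreducible unitary $V$ satisfies
\begin{equation}\label{ep}
\EP(V)=\begin{cases}1&\text{if $V$ is trivial or $V\cong\St$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{theo}\label{exist}
For every sufficiently large prime $n$ there is a standard representation $\Pi$ of $\GL_n(\A_K)$, unramified outside $p$, with $\Pi_\p\cong\St\otimes\eta$.
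\end{theo}

\begin{proof}
\emph{Step 1: a form with untwisted Steinberg component.}
The form $f$ of Lemma \ref{seed} has no complex multiplication, since it is special at $p$. By \cite{NT}, its $(n-1)$-th symmetric power is a cuspidal representation of $\GL_n(\A_\Q)$. Let $\Pi_0$ be its base change to $K$ \cite{AC}. As $n-1$ is even, $\Pi_{0,\p}\cong\St$. So $\Pi_0$ is cuspidal, and it is standard.

The representation $\Sym^{n-1}$ of $\SL_2$ factors through $\PGL_2\to\SO_n$. Hence $\Pi_0$ is unramified outside $p$, with local parameters of the form \eqref{par}. By Theorem \ref{bc}(3) it descends to an automorphic representation $\pi_0$ of $G(\A_\Q)$ with trivial central character, such that $\pi_{0,\infty}$ is trivial, $\pi_{0,p}\cong\St$, and $\pi_{0,q}^{U_q}\neq0$ for all $q\neq p$.

\emph{Step 2: an auxiliary prime.}
Let $\bar\rho_f$ be the representation of $f$ over $\overline{\F}_n$. For large $n$ it is irreducible \cite{Ri}, so by Dickson's list the abelianization of its projective image has order at most $4$. The compositum of $K$ with the field cut out by this projective image therefore meets $\Q(\zeta_n)$ in a field of degree at most $8<n-1$. By Chebotarev's theorem there is a prime $v\nmid npD$, split in $K$, such that $\bar\rho_f(\mathrm{Frob}_v)$ is scalar and $v\not\equiv1\pmod n$. Then the reduction of $\rho_n(\Pi_0)$ is trivial on the decomposition groups above $v$.

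Let $U\subset G(\A_\Q^{p,\infty})$ be the product of the $U_q$ for $q\neq p,v$ and of an Iwahori subgroup at $v$. The pro-order of this Iwahori subgroup is prime to $n$.

\emph{Step 3: a free action.}
Let $Z_G$ be the centre of $G$, and let $\cA$ be the space of smooth complex functions on
\[
Y=G(\Q)\backslash G(\A_\Q^\infty)/Z_G(\A_\Q^\infty)U.
\]
It is an admissible unitary representation of $P$. The group $\tilde I/I$ acts on the finite set $X=Y/I$, and we claim that this action is free.

A fixed point would give an element $\gamma\in G^{\rm ad}(\Q)$ lying in a conjugate of the image of $U\times\tilde I$, with nontrivial image in $\tilde I/I$. Since $G^{\rm ad}(\Q)$ is discrete in $G^{\rm ad}(\A_\Q^\infty)$, the order of $\gamma$ is finite. This order is divisible by $n$, as one sees at $p$, and prime to $n$, as one sees at $v$. This proves the claim.

\emph{Step 4: the congruence.}
The spherical Hecke operators at the split primes other than $p$ and $v$ have algebraic integer eigenvalues on $\cA$. Let $\cA_0$ be the sum of the eigenspaces whose eigenvalues are congruent to those of $\pi_0$ modulo the maximal ideal of $\overline{\Z}_n$. Let $O$ be the ring of integers of a sufficiently large finite extension of $\Q_n$. Then $\cA_0^I=M\otimes_O\C$, where $M$ is the localization of $O^X$ at a maximal ideal of the Hecke algebra.

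The module $M$ is a direct summand of $O^X$ over the local ring $O[\tilde I/I]$. By Step 3 it is free over this ring. Thus all characters of $\tilde I/I$ occur in $\cA_0^I$ with the same multiplicity. As $\eta$ is trivial on the stabilizers of the other facets, we get
\[
\EP(\cA_0\otimes\eta^{-1})=\EP(\cA_0).
\]
The right side is positive by \eqref{ep}, because $\pi_0$ contributes to it. So an automorphic representation $\pi$ contributing to $\cA_0$ has $\pi_p\cong\eta$ or $\pi_p\cong\St\otimes\eta$.

In the first case, strong approximation for $\SU(n)$ gives $\pi=\chi\circ\det$. Then $\chi^n=1$, since the central character is trivial. The determinant maps each factor of $U$ onto the maximal compact subgroup of $\U(1)(\Q_q)$. Hence $z\mapsto\chi(z/\bar z)$ is an everywhere unramified Hecke character of $K$ of order $n$. This is impossible once $n$ exceeds the class number of $K$. Therefore $\pi_p\cong\St\otimes\eta$.

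\emph{Step 5: ramification.}
Let $\Pi$ be the base change of $\pi$. It is isobaric and $\Pi_\p\cong\St\otimes\eta$ is square integrable, so $\Pi$ is cuspidal. It is standard. By Theorem \ref{bc} and Lemma \ref{sph}, it is unramified outside $p$ and $v$.

Let $w$ be a place above $v$. Since $\Pi_w$ has an Iwahori-fixed vector, inertia at $w$ acts unipotently in $\rho_n(\Pi)$. By the definition of $\cA_0$ and Chebotarev's theorem, $\rho_n(\Pi)$ and $\rho_n(\Pi_0)$ have the same semisimplified reduction. By Step 2, all eigenvalues of a Frobenius element at $w$ are congruent to $1$. If the monodromy operator were nonzero, two of them would have ratio $v$, whereas $v\not\equiv1\pmod n$. Hence $\Pi_w$ is unramified.
\end{proof}

\section{Analysis of the images II (almost simple class)}

In this section we prove the main result.

\begin{theo}\label{main}
Assume \textup{(H)}. For a set of primes $n$ of density one, there is a Galois extension $M_n/K$, unramified outside $p$ and Galois over $\Q$, such that $\Gal(M_n/K)$ is one of
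\[
\PSL_n(\F_{p^s}),\qquad\PSU_n(\F_{p^s}),\qquad A_n,\qquad S_n,
\]
for some $s\geq1$ depending on $n$.
\end{theo}

It remains to treat case 3 of Lemma \ref{tri}. The central element of order $n$ spares us a list of the quasisimple groups of degree $n$.

\begin{lemm}\label{simple}
Let $\Gamma$ be in case 3 of Lemma \ref{tri}, and suppose that it has no quotient of order $n$. Then $\Gamma/Z$ is $\PSL_n(\F_{p^s})$ or $\PSU_n(\F_{p^s})$ for some $s$.
\end{lemm}

\begin{proof}
Put $T=E/Z(E)$. Suppose that $n$ divides neither the order of the Schur multiplier of $T$ nor $[\Gamma:ZE]$. Then $Z\cap E=1$, and $\Gamma/E$ has a central Sylow $n$-subgroup of order $n$. By the Schur--Zassenhaus theorem this subgroup is a direct factor, contrary to the hypothesis. So $n$ divides one of the two numbers.

Since $n\geq5$, the tables of multipliers and outer automorphism groups \cite[\S5.1]{KL} leave two cases:
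\begin{enumerate}
\item[(a)] $T$ is $\PSL_d(\F_t)$ or $\PSU_d(\F_t)$ with $n\mid d$;
\item[(b)] $T$ is of Lie type over a field of order $t=\ell^e$ with $n\mid e$, and, up to conjugacy in $\Aut(T)$, the group $\Gamma/Z$ contains a field automorphism of order $n$.
\end{enumerate}

Consider (b). If $\ell\neq p$, the Landazuri--Seitz bounds \cite[\S5.3]{KL} give $n\geq(t-1)/2\geq(2^n-1)/2$, which is false. If $\ell=p$, Steinberg's theorem \cite[\S5.4]{KL} writes the representation of $E$ uniquely as a tensor product of Frobenius twists of restricted modules, indexed by $\Z/e\Z$. As $n$ is prime, exactly one factor is nontrivial. A field automorphism of order $n$ moves its index, so it does not preserve the isomorphism class of the representation. Every automorphism induced by $\Gamma$ preserves that class, so (b) cannot occur.

Consider (a), where $d\geq n>23$. A nontrivial irreducible projective representation of $T$ has dimension at least $d$. Equality holds only in the defining characteristic, and only for the natural module and its twists by automorphisms \cite[\S\S5.3, 5.4]{KL}. Thus $d=n$ and $t$ is a power of $p$. Only the inner-diagonal automorphisms preserve such a module, so $[\Gamma/Z:T]$ divides $n$. By the hypothesis this index is $1$.
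\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $a$, and let $n$ be a large prime, not projective, with $p^a\nmid n^2-1$. Theorem \ref{exist} and Lemma \ref{centre} give a representation $r$ with full centre. By Theorem \ref{geom} and Lemma \ref{simple}, the quotient of its image by the solvable radical is one of the four groups. Let $M_n$ be the corresponding field. It is Galois over $\Q$, because the field cut out by $r$ is Galois over $\Q$ and the solvable radical is characteristic.

The primes $n$ with $p^a\mid n^2-1$ have density at most $4/(p^a-p^{a-1})$, and the projective primes have density zero. Letting $a$ tend to infinity finishes the proof.
\end{proof}

\begin{coro}
Assume \textup{(H)}, and let $K'$ be the compositum of the finitely many quadratic extensions of $K$ unramified outside $p$. For every number field $L\supseteq K'$, infinitely many nonabelian finite simple groups are quotients of $G_{L,p}$.
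\end{coro}

\begin{proof}
The group $\Gal(M_nK'/K')$ is the simple socle $T_n$ of $\Gal(M_n/K)$. If $|T_n|>[L:K']!$, it has no proper subgroup of index at most $[L:K']$. Then $\Gal(M_nL/L)\cong T_n$.
\end{proof}

\begin{coro}\label{quad}
Let $p$ be any prime.
\begin{enumerate}
\item Let $q\equiv3\pmod4$ be a prime such that $q\geq29$ and $p$ splits in $\Q(\sqrt{-q})$. Then infinitely many almost simple groups, with socle of index at most $2$, are Galois groups of extensions of $\Q$ that are unramified outside $\{p,q,\infty\}$ and have ramification index at most $2$ at $q$.
\item For a set of squarefree integers $d$ of relative density one, $G_{\Q(\sqrt d),p}$ has infinitely many nonisomorphic almost simple quotients with socle of index at most $2$.
\end{enumerate}
\end{coro}

\begin{proof}
For part 1, apply Theorem \ref{main} to $K=\Q(\sqrt{-q})$ and take the image of $\Gal(M_n/\Q)$ in $\Aut(T_n)$. It contains $T_n$ with index at most $2$. This is clear if $\Gal(M_n/K)=T_n$, and otherwise it follows from $\Aut(A_n)=S_n$.

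If such a prime $q$ divides $d$, Abhyankar's lemma shows that these extensions become unramified at $q$ over $\Q(\sqrt d)$. Their Galois groups still contain $T_n$. The primes $q$ of part 1 have positive density, so the squarefree integers divisible by none of them have density zero.
\end{proof}

For example, for $p=2$ part 2 applies to every quadratic field ramified at $31$.

\begin{rema}\label{limits}
We cannot decide which of the four groups occurs for a given $n$. We expect the linear and unitary ones, but we have not excluded $S_n$. This is why we obtain simple groups over $K'$ and only almost simple groups over $K$. The method also does not reach $G_{\Q,p}$ itself. If $p$ does not split in $K$, the representation $\St\otimes\eta$ is not conjugate self-dual, so the ramification of $K/\Q$ at a second prime cannot be avoided.
\end{rema}

\end{document}
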